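\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{thmA}{Curvature Concentration: Theorem}
\newtheorem{thmB}[thmA]{Isospectral Compactness: Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{tech}{Technical Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Geometric Laplacians and Isospectral Compactness\\ in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two spectra determine a closed Riemannian manifold of any dimension up to finitely many diffeomorphism types and a $C^\infty$ compact set of metrics. They are the spectrum of the scalar Laplacian and that of the Bochner or Lichnerowicz Laplacian on tensors of any one sufficiently high rank. The same conclusion follows from the Bochner spectra on tensors of ranks $0,\dots,\lfloor n/4\rfloor+1$, where $n$ is the dimension, and from the spectrum of a single Lichnerowicz Laplacian on a suitable tensor bundle. Nothing is assumed about curvature, injectivity radius, conformal class or topology.

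The proof has two parts. First, by rescaling at a point of maximal curvature, we show that an isospectral family can degenerate only by concentrating a definite amount of curvature in $L^{n/2}$. In dimensions four and five this gives compactness from the scalar spectrum alone under an upper sectional curvature bound. Second, we show that an alternating sum of heat coefficients on tensor bundles is comparable to $\int|\Rm|^k$, for every even $k$. This excludes concentration.
\end{abstract}

\section{Introduction}

Osgood, Phillips and Sarnak proved in 1988 that the closed surfaces with a given Laplace spectrum form a compact set in the $C^\infty$ topology \cite{ops}. The \emph{isospectral compactness problem} asks for such a theorem in higher dimensions. It includes the question whether spectral data leave only finitely many possibilities for the underlying smooth manifold.

For a long time every answer required a geometric hypothesis. In dimension three, Brooks, Perry and Yang \cite{bpy} and Chang and Yang \cite{cy} worked in a fixed conformal class. Anderson \cite{and} assumed a lower bound for the length of closed geodesics, and Brooks, Perry and Petersen \cite{bpp} assumed negative curvature or a lower Ricci bound. In dimension four there are results for a conformal class under further restrictions \cite{lw}, \cite{xu}. In arbitrary dimension, Gursky \cite{gur} treated a conformal class with curvature bounded in $L^p$, $p>n/2$, and G.~Zhou \cite{zhou} proved compactness under a two-sided pointwise curvature bound.

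In 2026, Li, Wu and J.~Zhou removed all hypotheses in dimension three \cite{lwz}. They show from the heat coefficients that large curvature forces a closed geodesic shorter than the curvature scale, and that the shortest such geodesic produces a singularity of the wave trace. The dimension is essential. The second heat coefficient bounds the curvature in $L^2$, and the exponent $2$ exceeds the scale invariant exponent $n/2$ only for $n\leq3$. To our knowledge, no finite collection of spectra has previously been shown to give compactness without a geometric hypothesis in any dimension $n\geq4$.

Our approach is guided by Rowlett's work on asymptotically conic convergence \cite{row}. There a degenerating family of metrics is magnified by a factor $\epsilon^{-1}$ until a complete model space $Z$ appears, and the heat kernels of geometric Laplacians are compared with those of $Z$ in the time variable $t/\epsilon^2$. In particular, $Z$ contributes to the $k$-th heat coefficient at the order $\epsilon^{n-2k}$. We use this in the opposite direction. In an isospectral family the heat coefficients are constant, so a degeneration is impossible if, for some $k>n/2$, a combination of $k$-th coefficients has a positive definite integrand. The scalar Laplacian does not provide such a coefficient, but geometric Laplacians on tensor bundles do.

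\begin{defn}
By a geometric Laplacian we mean an operator $P=\nabla^*\nabla+V$ on a vector bundle with metric and compatible connection, where $V$ is a self-adjoint endomorphism of any sign. On $TM^{\otimes N}$ we have the Bochner Laplacian $B_N=\nabla^*\nabla$ and the Lichnerowicz Laplacian $L_N=\nabla^*\nabla+q_N$, with $q_N$ given by \eqref{eq:q}. Both $B_0$ and $L_0$ are the scalar Laplacian $\Delta$. We write $L_{A,N}=\Delta^{\oplus A}\oplus L_N$ for the Lichnerowicz Laplacian on $\R^A\oplus TM^{\otimes N}$.
\end{defn}

Manifolds are smooth, closed and connected unless we say otherwise, and spectra are counted with multiplicity. The first theorem concerns the scalar spectrum alone.

\begin{thmA}
For each $n\geq2$ there is $\eta>0$ with the following property. A family $\cF$ of Riemannian $n$-manifolds which are isospectral for $\Delta$ is precompact in the $C^\infty$ topology if and only if there is $\Lambda>0$ such that
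\begin{equation}\label{eq:small}
\int_{\{|\Rm|>\Lambda\}}|\Rm|^{n/2}\leq\eta\quad\textrm{for every member of }\cF.
\end{equation}
In particular, $\cF$ is precompact in each of the following cases:
\begin{enumerate}
\item[(i)] $\int|\Rm|^p$ is bounded on $\cF$ for some $p>n/2$;
\item[(ii)] $n\in\{4,5\}$ and the sectional curvatures have a common upper bound.
\end{enumerate}
\end{thmA}

The second theorem is the main result. It has no geometric hypothesis.

\begin{thmB}
Let $n\geq4$ and $m=\lfloor n/4\rfloor+1$. There are an integer $N_0(n)$, and for each $N\geq N_0(n)$ an integer $A(n,N)$, with the following property. Prescribe any one of these data:
\begin{enumerate}
\item[(a)] the spectra of $B_0,\dots,B_m$, or the spectra of $L_0,\dots,L_{2m}$;
\item[(b)] the spectrum of $\Delta$ and the spectrum of one operator $B_N$ or $L_N$ with $N\geq N_0(n)$;
\item[(c)] the spectrum of one operator $L_{A,N}$ with $N\geq N_0(n)$ and $A=A(n,N)$.
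\end{enumerate}
Then the Riemannian $n$-manifolds having the prescribed data form a compact set in the $C^\infty$ topology, and they belong to finitely many diffeomorphism types.
\end{thmB}

\textbf{Remark:} For $4\leq n\leq7$, part (a) uses only the Bochner Laplacians on functions, $1$-forms and $2$-tensors. Part (c) is the statement of \cite{ops}, in every dimension, for one geometric Laplacian. In general compactness cannot be improved to finiteness up to isometry, since there are continuous deformations which preserve all of these spectra \cite{dg}. We do not prove that the spectrum of $\Delta$ alone suffices when $n\geq4$. That form of the problem remains open, and Theorem 1 reduces it to \eqref{eq:small}.

\medskip

Section 2 fixes the notation, and sections 3 and 4 collect the geometric and analytic tools. Theorem 1 is proved in section 5. The scalar case of Lemma \ref{lem:wave}, and its use at the scale of the maximal curvature, are due to \cite{lwz}. We include a proof because we need it for bundles. The main new ingredient is Technical Theorem \ref{tech:tensor} in section 6. Its method, in which an alternating sum of traces removes everything except a term given by Mehler's formula, is borrowed from the local index theorem \cite{bgv}. An antecedent is Patodi's recovery of $\int|\Rm|^2$ from the spectra on forms \cite{pat}. Theorem 2 is proved in section 7. From \cite{row} we take the rescaling principle described above, but none of the theorems.

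\section{Smooth Convergence and Tensor Laplacians}

\begin{defn}
A sequence $(M_i,g_i)$ converges to $(M,g)$ in the $C^\infty$ topology if, for large $i$, there are diffeomorphisms $\phi_i:M\to M_i$ such that $\phi_i^*g_i\to g$ with all derivatives. A family is precompact if each sequence in it has a convergent subsequence. It is compact if, in addition, it contains the limits.
\end{defn}

We write $\Rm$, $\Ric$ and $S$ for the Riemann, Ricci and scalar curvatures. In an orthonormal frame, $R_{ijij}$ is a sectional curvature. Give $\so(n)\cong\Lambda^2\R^n$ the inner product $\langle X,Y\rangle=-\frac12\tr XY$, and let $\{X_a\}$ be an orthonormal basis. The curvature operator $\cR=(\cR_{ab})$ is normalized to be the identity on the unit sphere, so $|\Rm|^2=4\tr\cR^2$. If $\sigma_N$ is the representation of $\so(n)$ on $(\R^n)^{\otimes N}$, then
\begin{equation}\label{eq:q}
q_N=-\sum_{a,b}\cR_{ab}\,\sigma_N(X_a)\sigma_N(X_b).
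\end{equation}
Thus $q_1=\Ric$, and $L_N$ restricts to the Hodge Laplacian on $N$-forms.

\begin{defn}
For an integer $k\geq2$, the curvature energies of order $k$ are
$$U_k=\int_M|\Rm|^k,\qquad W_k=\int_M|\nabla^{k-2}\Rm|^2,\qquad Y_k=U_k+W_k.$$
\end{defn}

All three scale in the same way:
\begin{equation}\label{eq:scale}
Y_k(g)=\epsilon^{n-2k}\,Y_k(\epsilon^{-2}g).
\end{equation}

\textbf{Remarks}
\begin{enumerate}
\item If $g_\epsilon$ converges asymptotically conically with model space $Z$, as in \cite{row}, then $\liminf\epsilon^{2k-n}U_k(g_\epsilon)\geq\int_Z|\Rm|^k$. For $k>n/2$, a bound for $U_k$ therefore forces $Z$ to be flat. In section 5 we make this argument without assuming any structure for the degeneration.
\item The scalar heat coefficients do not bound $U_k$ in general. A well known example is the product of the unit $3$-sphere and a closed hyperbolic $3$-manifold. The factors $e^t$ and $e^{-t}$ in the two heat expansions cancel, so all coefficients after the volume vanish. Finite covers of this product, scaled to volume one, have the same heat coefficients and unbounded $U_k$.
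\end{enumerate}

\section{Geometric Preliminaries}

In this section the constants depend on $n$ and on the indices shown, and never on the manifold.

\subsection{Curvature integrals}

A \emph{complete contraction of weight $2k$ with $s$ factors} is a function obtained by contracting in pairs all indices of
$$\nabla^{j_1}\Rm\otimes\dots\otimes\nabla^{j_s}\Rm,\qquad\sum_i(j_i+2)=2k.$$
Suppose that a universal polynomial of weight $2k$ in the components of the $\nabla^j\Rm$ has a value independent of the orthonormal frame. Averaging over $O(n)$ and applying Weyl's theorem on invariants shows that it is a linear combination of complete contractions.

The next lemma rests on Hamilton's interpolation argument \cite[\S12]{ham82}, which involves no Sobolev constant.

\begin{lemma}\label{lem:int}
Let $k\geq3$.
\begin{enumerate}
\item[(1)] For $0\leq j\leq k-2$, we have $\|\nabla^j\Rm\|_{L^{2k/(j+2)}}\leq CY_k^{(j+2)/(2k)}$.
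\item[(2)] If $I$ is the integral of a complete contraction of weight $2k$, then $|I|\leq CY_k$. If there are at least three factors, then $|I|\leq\delta W_k+C_\delta U_k$ for every $\delta>0$.
\item[(3)] $W_k\leq C\int|\nabla^{k-2}\Ric|^2+CU_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p_j=2k/(j+2)$ and $\alpha_j=\|\nabla^j\Rm\|_{L^{p_j}}$. Let $1\leq j\leq k-3$, $p=p_j>2$ and $\psi=\nabla^{j-1}\Rm$. Integration by parts gives
$$\int|\nabla\psi|^p\leq(p-2+n)\int|\psi|\,|\nabla\psi|^{p-2}|\nabla^2\psi|.$$
Since $1/p_{j-1}+1/p_{j+1}=2/p$, H\"older's inequality yields $\alpha_j^2\leq C\alpha_{j-1}\alpha_{j+1}$. If one of the $\alpha_j$ vanishes, it follows that $\nabla\Rm=0$. Otherwise $\log\alpha_j+C'j^2$ is a convex sequence. In both cases,
\begin{equation}\label{eq:convex}
\alpha_j\leq C\alpha_0^{1-j/(k-2)}\alpha_{k-2}^{j/(k-2)}.
\end{equation}
As $\alpha_0^k=U_k$ and $\alpha_{k-2}^2=W_k$, this proves (1).

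A complete contraction with one factor is a divergence and has integral zero. If there are $s\geq2$ factors, the total number of derivatives is $2k-2s\leq2(k-2)$. So at most one factor carries more than $k-2$ derivatives. If one does, we integrate by parts until it carries exactly $k-2$. We may thus assume that all $j_i\leq k-2$. Since $\sum1/p_{j_i}=1$, H\"older's inequality and \eqref{eq:convex} give
$$|I|\leq CU_k^{1-\theta}W_k^\theta,\qquad\theta=\frac{k-s}{k-2}.$$
Here $0\leq\theta\leq1$, and $\theta<1$ when $s\geq3$. Young's inequality proves (2).

The second Bianchi identity expresses $\nabla^*\nabla\Rm$ as a linear function of $\nabla^2\Ric$ plus a quadratic function of $\Rm$. After commuting derivatives, $\nabla^*\nabla\nabla^{k-3}\Rm$ is therefore a linear function of $\nabla^{k-1}\Ric$ plus contractions of $\nabla^i\Rm\otimes\nabla^j\Rm$ with $i+j=k-3$. Pair this with $\nabla^{k-3}\Rm$ and integrate by parts once in the linear term. By (2),
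$$W_k\leq CW_k^{1/2}\|\nabla^{k-2}\Ric\|_{L^2}+\tfrac14W_k+CU_k,$$
which implies (3).
\end{proof}

\subsection{Pointwise bounds and compactness}

\begin{lemma}\label{lem:sup}
Suppose that $|\Rm|\leq1$ and $\inj(M)\geq\frac12$. If $j\geq0$ and $l$ are integers with $2l>n(j+3)$, then
$$\sup_M|\nabla^j\Rm|\leq C\left(Y_l^{(j+2)/(2l)}+Y_l^{(j+3)/(2l)}\right).$$
\end{lemma}

\begin{proof}
By the Rauch comparison theorem, the metric in normal coordinates on any ball $D$ of radius $\frac14$ is uniformly equivalent to the Euclidean metric. Let $p=2l/(j+3)>n$. Morrey's inequality for the Lipschitz function $|\nabla^j\Rm|$, with the inequalities of Kato and H\"older, gives
$$\sup_D|\nabla^j\Rm|\leq C\left(\|\nabla^j\Rm\|_{L^{2l/(j+2)}(D)}+\|\nabla^{j+1}\Rm\|_{L^p(D)}\right).$$
Since $l>j+3$, Lemma \ref{lem:int}(1) applies to both terms.
\end{proof}

We use the Cheeger--Gromov theorem in the following form \cite{ham95}: \emph{a family with a common upper bound for the volume, a common positive lower bound for the injectivity radius, and a common bound for $\sup|\nabla^j\Rm|$ for each $j$, is precompact.} The diameter is bounded under these hypotheses, by packing disjoint balls along a minimizing geodesic.

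\section{Analytic Preliminaries}

\subsection{Heat coefficients}

Let $P=\nabla^*\nabla+V$ be a geometric Laplacian whose connection has curvature $\Omega$. As $t\to0$, its heat kernel satisfies
$$H(x,x,t)\sim(4\pi t)^{-n/2}\sum_{k\geq0}e_k(x)t^k.$$
The numbers $a_k(P)=\int_M\tr e_k$ are determined by the spectrum, and $a_0(P)$ is the rank times the volume. We need three known facts.

\medskip
\noindent\textbf{(H1)} (Gilkey \cite[\S\S1.8, 4.1]{gil}.) In an orthonormal frame, the endomorphism $e_k$ is a noncommutative polynomial in the components of $\nabla^j\Rm$, $\nabla^j\Omega$ and $\nabla^jV$. The polynomial depends only on $n$ and $k$, and in particular not on the bundle. It is homogeneous of weight $2k$ when each of these variables has weight $j+2$.

\medskip
\noindent\textbf{(H2)} (Branson, Gilkey and \O rsted \cite{bgo}.) For $k\geq3$ there is a constant $c_k>0$ such that, with $j=k-2$,
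\begin{align*}
a_k(P)=(-1)^kc_k\int_M\tr\Big\{&\big((k^2-k-1)|\nabla^jS|^2+2|\nabla^j\Ric|^2\big)\mathrm{Id}\\
&-4(2k+1)(k-1)\nabla^jS\cdot\nabla^jV+2(2k+1)\nabla^j\Omega\cdot\nabla^j\Omega\\
&+4(4k^2-1)\nabla^jV\cdot\nabla^jV+\dots\Big\}.
\end{align*}
The omitted terms are universal, of weight $2k$, and have at least three factors.

\medskip
\noindent\textbf{(H3)} (Sakai \cite{sak}.) With our sign convention,
$$45360\,a_3(\Delta)=\int_M\left(-142|\nabla S|^2-26|\nabla\Ric|^2-7|\nabla\Rm|^2+\Phi(\Rm)\right),$$
where
\begin{align*}
\Phi(\Rm)={}&35S^3-42S|\Ric|^2+42S|\Rm|^2-36\tr\Ric^3\\
&+20R_{ik}R_{jl}R_{ijkl}-8R_{ij}R_{iklp}R_{jklp}+24R_{ijkl}R_{klpq}R_{pqij}.
\end{align*}

Combining (H2) with parts (2) and (3) of Lemma \ref{lem:int}, we obtain
\begin{equation}\label{eq:garding}
(-1)^ka_k(\Delta)\geq cW_k-CU_k\qquad(k\geq3),
\end{equation}
where $c,C>0$ depend only on $n$ and $k$.

\subsection{The wave trace below the conjugate radius}

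Let $\Sigma(t)=\sin(t\sqrt P)/\sqrt P$. This is an entire function of $P$, so the finitely many nonpositive eigenvalues cause no difficulty. The distribution $w(t)=\Tr\Sigma(t)$ is determined by the spectrum, and so is
$$T(P)=\sup\{T\in[0,1]:w\textrm{ is smooth on }(0,T)\}.$$

\begin{lemma}\label{lem:wave}
We have $T(P)>0$. If parallel transport around every loop has positive trace, and $K=\max|\Rm|$, then
$$\inj(M)\geq\tfrac12\min\{T(P),\pi K^{-1/2}\}.$$
\end{lemma}

\begin{proof}
Let $\chi_+^a(s)=s_+^a/\Gamma(a+1)$, continued analytically in $a$ as a distribution. Recall that $\chi_+^a*\chi_+^b=\chi_+^{a+b+1}$.

Fix $\rho>0$ smaller than the conjugate radius. For each $x$, the map $\exp_x$ is a local diffeomorphism near the ball $\{|v|\leq\rho\}\subset T_xM$. Pull back the metric, the bundle $E$ and the operator to this ball. Its linear coordinates are then normal coordinates, and we can apply Hadamard's construction (\cite[\S17.4]{hor}, and \cite[Chapter 2]{bgp} for bundles; compare \cite{ber}). It gives homomorphisms $u_\nu(x,v):E_x\to E_{\exp_xv}$, smooth in $(x,v)$, such that for every $J$
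$$(\partial_t^2+P)\sum_{\nu=0}^Ju_\nu F_\nu=\delta_{(0,0)}\,\mathrm{Id}+(Pu_J)F_J.$$
Here $F_\nu(t,v)$ is supported in $\{t\geq|v|\}$, and for $t>0$ it equals $\gamma_\nu\chi_+^{\nu-(n-1)/2}(t^2-|v|^2)$ with $\gamma_\nu>0$. For large $J$, $F_J$ has any prescribed finite number of continuous derivatives. The coefficient $u_0$ is a positive function times parallel transport along the geodesic with initial vector $v$.

For $t<\rho$, push this identity forward to $M$ by summing over the preimages under $\exp_x$. We obtain a forward parametrix whose error $Q_J(t,y,x)$ is as differentiable as we wish. By Duhamel's formula, the parametrix and the kernel of $\Sigma(t)$ differ for $0<t<\rho$ by
$$\int_0^t\Sigma(t-t')Q_J(t',\cdot,x)\,dt'.$$
The wave group is bounded on Sobolev spaces, locally uniformly in time. So, given $r$, this difference is of class $C^r$ once $J$ is large.

We next take the trace. The set of geodesic loops
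$$\mathcal G=\{(x,v):0<|v|\leq\rho,\ \exp_xv=x\}$$
is compact, since $|v|\geq2\inj(M)$ on it. Its fibers over $M$ have bounded cardinality, because $\exp_x$ is injective on balls of a uniform radius centered in $\{|v|\leq\rho\}$. Let $\lambda$ be the measure on $\mathcal G$ obtained by counting in the fibers and integrating over $M$. Let $\mu_\nu$ be the image of $\gamma_\nu(\tr u_\nu)\lambda$ under the map $(x,v)\mapsto|v|^2$. After pairing with a test function in $t\in(0,\rho)$, all the kernels above are continuous and can be integrated over the diagonal. The terms with $v=0$ are smooth for $t>0$. Hence, in the variable $s=t^2$,
\begin{equation}\label{eq:trace}
w(\sqrt s)-F(s)\in C^r(0,\rho^2),\qquad F=\sum_{\nu=0}^J\chi_+^{\nu-(n-1)/2}*\mu_\nu.
\end{equation}
If $\rho<\inj(M)$, then $\mathcal G$ is empty and $F=0$. Since $r$ is arbitrary, $T(P)>0$.

Now assume the trace condition, and suppose that $\ell=2\inj(M)$ is smaller than both $T(P)$ and $\pi K^{-1/2}$. Choose $\rho>\ell$ smaller than both as well. The conjugate radius is at least $\pi K^{-1/2}$, so \eqref{eq:trace} holds. We take $r=n+2$. All the $\mu_\nu$ are supported in $[\ell^2,\rho^2]$. Since $\tr u_0>0$ on the compact set $\mathcal G$, the measure $\mu_0$ is nonnegative and $|\mu_\nu|\leq C\mu_0$ for $\nu\leq J$. The constants in the rest of this proof may depend on $M$.

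By Klingenberg's lemma there is $(x_0,v_0)\in\mathcal G$ with $|v_0|=\ell$. As $v_0$ is not a conjugate vector, the implicit function theorem gives a smooth solution $v(x)$ of $\exp_xv(x)=x$ near $x_0$, with $v(x_0)=v_0$. Then $|v(x)|^2\leq\ell^2+Cd(x,x_0)$, so
$$\mu_0([\ell^2,\ell^2+\delta])\geq c\delta^n$$
for small $\delta>0$. The continuous function
$$G=\chi_+^{(n-1)/2}*F=\sum_{\nu=0}^J\chi_+^{\nu+1}*\mu_\nu$$
therefore satisfies
$$G(\ell^2+\delta)\geq(1-C\delta)\int(\ell^2+\delta-s)_+\,d\mu_0(s)\geq c'\delta^{n+1}.$$
On the other hand, $w$ is smooth on $(0,\rho)$, so \eqref{eq:trace} shows that $F$ is of class $C^{n+2}$ near $\ell^2$. It vanishes for $s<\ell^2$. Thus $F(\ell^2+\delta)=O(\delta^{n+2})$, and the same holds for $G$. This is a contradiction.
\end{proof}

\section{Curvature Concentration}

The rescaling argument is needed both for $\Delta$ and for $L_{A,N}$, so we isolate the two properties that it uses.

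\begin{defn}
Fix $n$, and let $P$ be $\Delta$ or one of the operators $L_{A,N}$, considered on all Riemannian $n$-manifolds. We call $P$ admissible if the following hold.
\begin{enumerate}
\item Parallel transport around every loop has positive trace.
\item There are $l_0$ and constants $C_l$, independent of the manifold, such that
$$Y_l\leq C_l\left(|a_l(P)|+U_l\right)\quad\textrm{for all }l\geq l_0.$$
\end{enumerate}
\end{defn}

By \eqref{eq:garding}, $\Delta$ is admissible.

\begin{tech}\label{tech:rescale}
If $P$ is admissible, there is $\eta>0$ such that every family which is isospectral for $P$ and satisfies \eqref{eq:small} for some $\Lambda$ is precompact. In particular, a family which is isospectral for $P$ is precompact if $\int|\Rm|^p$ is bounded on it for some $p>n/2$.
\end{tech}

We first bound the length scale of the members from below, and then estimate all derivatives of the curvature.

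\subsection{Rescaling}

The volume, the coefficients $a_l(P)$ and the number $T=T(P)\in(0,1]$ are the same for all members of the family. For a member $(M,g)$ put
$$K=\max|\Rm|,\qquad\epsilon=\min\{T,K^{-1/2}\},\qquad\tilde g=\epsilon^{-2}g.$$
By Lemma \ref{lem:wave}, the metric $\tilde g$ has $|\Rm|\leq1$ and injectivity radius at least $\frac12$. We claim that $\epsilon$ has a positive lower bound on the family.

\subsubsection{Case 1: $\epsilon=T$.}

Here $\epsilon$ is a positive spectral invariant, and there is nothing to prove.

\subsubsection{Case 2: $\epsilon=K^{-1/2}$.}

In this case the curvature of $\tilde g$ has norm one at some point. Fix $l\geq l_0$ with $2l>3n$. Lemma \ref{lem:sup} with $j=0$ gives $Y_l(\tilde g)\geq c(n,l)>0$. By \eqref{eq:scale} and admissibility,
\begin{equation}\label{eq:bubble}
\epsilon^{n-2l}\leq C_*\left(|a_l(P)|+U_l(g)\right),
\end{equation}
where $C_*$ does not depend on the manifold or on the family. Since $|\Rm|\leq\epsilon^{-2}$ for $g$, hypothesis \eqref{eq:small} gives
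$$U_l(g)\leq\Lambda^l\Vol(M)+\epsilon^{n-2l}\int_{\{|\Rm|>\Lambda\}}|\Rm|^{n/2}\leq\Lambda^l\Vol(M)+\eta\,\epsilon^{n-2l}.$$
We choose $\eta=1/(2C_*)$. Then \eqref{eq:bubble} implies
$$\epsilon^{n-2l}\leq2C_*\left(|a_l(P)|+\Lambda^l\Vol(M)\right).$$
As $n-2l<0$, the claim follows.

\subsection{Higher derivatives}

We now have $\epsilon_0\leq\epsilon\leq1$ on the family, for some $\epsilon_0>0$. Hence $\inj(M,g)\geq\epsilon_0/2$, and $U_l(g)\leq\epsilon_0^{-2l}\Vol(M)$ for every $l$. Admissibility bounds $Y_l(g)$, and so also $Y_l(\tilde g)$, for each $l\geq l_0$. Lemma \ref{lem:sup} then bounds every covariant derivative of the curvature of $\tilde g$, and hence of $g$. The Cheeger--Gromov theorem gives precompactness.

Finally, for $p>n/2$,
$$\int_{\{|\Rm|>\Lambda\}}|\Rm|^{n/2}\leq\Lambda^{n/2-p}\int|\Rm|^p.$$
So an $L^p$ bound implies \eqref{eq:small} for large $\Lambda$. This proves Technical Theorem \ref{tech:rescale}. \hfill$\Box$

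\subsection{The scalar spectrum}

\begin{thm}
For each $n\geq2$ there is $\eta>0$ such that a family of $n$-manifolds, isospectral for $\Delta$, is precompact if and only if it satisfies \eqref{eq:small} for some $\Lambda$. It is precompact if (i) $\int|\Rm|^p$ is bounded for some $p>n/2$, or if (ii) $n\in\{4,5\}$ and the sectional curvatures have a common upper bound.
\end{thm}

\begin{proof}
A precompact family has bounded curvature, so it satisfies \eqref{eq:small}. The converse and (i) are Technical Theorem \ref{tech:rescale} for $P=\Delta$.

For (ii), first consider an algebraic curvature tensor in dimension $4$ or $5$ with nonnegative sectional curvature. All sectional curvatures and all eigenvalues $r_i$ of $\Ric$ lie in $[0,S/2]$. In particular $|\Rm|\leq CS$, and
$$|\Ric|^2\leq\tfrac12S^2,\qquad\tr\Ric^3\leq\tfrac14S^3,\qquad R_{ij}R_{iklp}R_{jklp}\leq\tfrac12S|\Rm|^2.$$
In an eigenbasis of $\Ric$ we also have $R_{ik}R_{jl}R_{ijkl}=\sum r_ir_jR_{ijij}\geq0$.

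In these dimensions, each unit $2$-form can be written as $\omega=a\,e_1\wedge e_2+b\,e_3\wedge e_4$ in some orthonormal frame. Berger's inequality \cite{berger} bounds $|R_{1234}|$ by $\frac23$ of the difference between the largest and smallest sectional curvatures. Therefore
$$\langle\cR\omega,\omega\rangle\geq-2|ab|\,|R_{1234}|\geq-\tfrac13S,$$
and so $R_{ijkl}R_{klpq}R_{pqij}=8\tr\cR^3\geq-\frac23S|\Rm|^2$. Altogether,
$$\Phi(\Rm)\geq(35-21-9)S^3+(42-4-16)S|\Rm|^2\geq c|\Rm|^3.$$

Now suppose that the sectional curvatures of $M$ are at most $\kappa$, where $\kappa\geq0$. Apply the last inequality to $\kappa\Rm_1-\Rm$, where $\Rm_1$ is the curvature tensor of the unit sphere. Since $\Phi$ is a homogeneous cubic, Young's inequality gives $-\Phi(\Rm)\geq c'|\Rm|^3-C\kappa^3$. By (H3),
$$c'U_3\leq-45360\,a_3(\Delta)+C\kappa^3\Vol(M).$$
As $3>n/2$, case (i) applies.
\end{proof}

\section{Heat Kernels on Tensor Bundles}

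We now study how the $k$-th heat coefficient on $TM^{\otimes N}$ depends on $N$.

\begin{tech}\label{tech:tensor}
Let $k\geq2$ be even. Let either $P_N=B_N$ and $d=k/2$, or $P_N=L_N$ and $d=k$. Then for every $N\geq0$,
\begin{equation}\label{eq:poly}
n^{-N}a_k(P_N)=\sum_{j=0}^d(-1)^j\binom Nj I_j.
\end{equation}
Each $I_j$ is the integral of a linear combination of complete contractions of weight $2k$, with coefficients independent of $N$ and of the manifold. Moreover,
\begin{equation}\label{eq:top}
I_d=\sum_{N=0}^d(-1)^N\binom dNn^{-N}a_k(P_N),\qquad c_0U_k\leq I_d\leq C_0U_k,
\end{equation}
where $c_0,C_0>0$ depend only on $n$ and $k$.
\end{tech}

We write $e_k$ as a sum of words in the $X_a$, compute the trace of each word, and then identify the contribution of the longest words.

\subsection{Words}

Fix a point and an orthonormal frame, and let $\omega_{ij}\in\so(n)$ be the components of the curvature of $TM$. The curvature of $TM^{\otimes N}$ is
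$$\Omega_{ij}=\sum_a\langle\omega_{ij},X_a\rangle\,\sigma_N(X_a).$$
The bundle map induced by $\sigma_N$ is parallel. So covariant derivatives of $\Omega$, and of $q_N$ in \eqref{eq:q}, are obtained by differentiating only the curvature tensor. For a word $\mathbf a=(a_1,\dots,a_r)$ of length $|\mathbf a|=r$, put $\sigma_N(\mathbf a)=\sigma_N(X_{a_1})\cdots\sigma_N(X_{a_r})$. Substitution in (H1) gives
\begin{equation}\label{eq:words}
e_k=\sum_{\mathbf a}\beta_{\mathbf a}\,\sigma_N(\mathbf a).
\end{equation}
The $\beta_{\mathbf a}$ are universal polynomials of weight $2k$ in the components of the $\nabla^j\Rm$, and they do not depend on $N$. The factors of a monomial in (H1) contribute letters as follows.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Factor & Weight & Number of letters\\
\hline
$\nabla^j\Rm$ & $j+2$ & $0$\\
$\nabla^j\Omega$ & $j+2$ & $1$\\
$\nabla^jq_N$ (for $L_N$ only) & $j+2$ & $2$\\
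\hline
\end{tabular}
\end{center}

A monomial has at most $k$ factors, so every word in \eqref{eq:words} has length at most $2d$. For $B_N$, the words of length $2d=k$ come exactly from the monomials consisting of $k$ undifferentiated factors $\Omega$. For $L_N$, the words of length $2d=2k$ come exactly from the monomial $V^k$. We record the longest words in the commutative polynomial
$$b(\xi)=\sum_{|\mathbf a|=2d}\beta_{\mathbf a}\,\xi_{a_1}\cdots\xi_{a_{2d}},\qquad\xi=\sum_a\xi_aX_a\in\so(n).$$

\subsection{Traces}

For a smooth function $\varphi$ on $SO(n)$ and a word of length $r$, define
$$D_{\mathbf a}\varphi=\partial_{s_1}\cdots\partial_{s_r}\big|_{s=0}\,\varphi\left(e^{s_1X_{a_1}}\cdots e^{s_rX_{a_r}}\right).$$
For the empty word this is evaluation at the identity. Let $f(h)=1-\frac1n\tr h$. The character of $(\R^n)^{\otimes N}$ is $(\tr h)^N=n^N(1-f(h))^N$, so
\begin{equation}\label{eq:char}
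n^{-N}\tr\sigma_N(\mathbf a)=\sum_{j\geq0}(-1)^j\binom NjD_{\mathbf a}(f^j).
\end{equation}
Since $f(e^X)=\frac1n|X|^2+O(|X|^4)$ for $X\in\so(n)$, we have
$$f\left(e^{s_1X_{a_1}}\cdots e^{s_rX_{a_r}}\right)=\frac1n\Big|\sum_is_iX_{a_i}\Big|^2+O(|s|^3).$$
Hence $D_{\mathbf a}(f^j)=0$ if $r<2j$. To treat $r=2j$, let $\xi$ be a standard Gaussian vector in $\so(n)$, with expectation $\EE$. Comparing terms of degree $2j$ in the identity $e^{|X|^2}=\EE\,e^{\sqrt2\langle\xi,X\rangle}$ gives
\begin{equation}\label{eq:wick}
D_{\mathbf a}(f^j)=(2/n)^j\,j!\;\EE\left[\xi_{a_1}\cdots\xi_{a_{2j}}\right]\qquad(|\mathbf a|=2j).
\end{equation}

Put $\iota_j=\sum_{\mathbf a}\beta_{\mathbf a}D_{\mathbf a}(f^j)$, which vanishes for $j>d$. By \eqref{eq:words} and \eqref{eq:char},
$$n^{-N}\tr e_k(P_N)=\sum_{j=0}^d(-1)^j\binom Nj\iota_j.$$
Binomial inversion gives
$$\iota_j=\sum_{N=0}^j(-1)^N\binom jNn^{-N}\tr e_k(P_N).$$
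Thus $\iota_j$ is independent of the frame, and so it is a linear combination of complete contractions. With $I_j=\int\iota_j$ we obtain \eqref{eq:poly} and the identity in \eqref{eq:top}. Only the longest words contribute to $\iota_d$, and \eqref{eq:wick} shows that
$$\iota_d=(2/n)^d\,d!\;\EE\,b(\xi).$$
This is a homogeneous polynomial of degree $k$ in $\Rm$, with no derivatives, which gives the upper bound in \eqref{eq:top}. It remains to prove that $\EE\,b(\xi)\geq c|\Rm|^k$.

\subsection{The Bochner Laplacian}

In the universal polynomial of (H1), keep only the monomials consisting of $k$ undifferentiated factors $\Omega$, and let these factors commute. The result is a homogeneous polynomial $p_k$ of degree $k$ on skew-symmetric $n\times n$ matrices. By construction,
$$b(\xi)=p_k(\omega^\xi),\qquad\omega^\xi_{ij}=\langle\omega_{ij},\xi\rangle.$$

We can compute $p_k$ from an example. Let $\Theta$ be a real skew-symmetric matrix with nonzero eigenvalues $\pm i\theta_1,\pm i\theta_2,\dots$, and take a Hermitian line bundle over Euclidean $\R^n$ with constant curvature $i\Theta$. Its $k$-th local heat coefficient is $p_k(i\Theta)$. Mehler's formula for a constant magnetic field \cite{ahs} states that
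$$H(x,x,t)=(4\pi t)^{-n/2}\prod_\nu\frac{t\theta_\nu}{\sinh t\theta_\nu}.$$
Replacing $t$ by $-it$ in the Taylor series of the product, we find
$$\sum_kp_k(\Theta)t^k=\prod_\nu\frac{t\theta_\nu}{\sin t\theta_\nu}.$$
Every even Taylor coefficient of $x/\sin x=\prod_{j\geq1}\left(1-x^2/(\pi j)^2\right)^{-1}$ is positive, and the odd ones vanish. Since $k$ is even,
$$p_k(\Theta)\geq c\sum_\nu\theta_\nu^k\geq c'\Big(\sum_{i,j}\Theta_{ij}^2\Big)^{k/2}.$$
Finally $\EE\sum_{i,j}(\omega^\xi_{ij})^2=\sum_{i,j}|\omega_{ij}|^2=\frac12|\Rm|^2$. Jensen's inequality now gives $\EE\,b(\xi)\geq c''|\Rm|^k$.

\subsection{The Lichnerowicz Laplacian}

A constant scalar potential on a flat torus shows that the coefficient of $V^k$ in (H1) is $(-1)^k/k!$. By \eqref{eq:q}, it follows that $b(\xi)=\langle\cR\xi,\xi\rangle^k/k!$. Since $k$ is even, Jensen's inequality gives
$$k!\,\EE\,b(\xi)\geq\left(\EE\langle\cR\xi,\xi\rangle^2\right)^{k/2}=\left((\tr\cR)^2+2\tr\cR^2\right)^{k/2}\geq2^{-k/2}|\Rm|^k.$$
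This proves Technical Theorem \ref{tech:tensor}. \hfill$\Box$

\medskip
\textbf{Remark:} For $k=2$ we have $p_2(\Theta)=\frac1{12}\sum\Theta_{ij}^2$, and \eqref{eq:top} reduces to the classical identity $n\,a_2(\Delta)-a_2(B_1)=\frac1{12}\int|\Rm|^2$.

\section{Isospectral Compactness}

\begin{thm}
Let $n\geq4$ and $m=\lfloor n/4\rfloor+1$. There are integers $N_0(n)$ and $A(n,N)$ such that the Riemannian $n$-manifolds sharing any one of the following data form a $C^\infty$ compact set, with finitely many diffeomorphism types:
\begin{enumerate}
\item[(a)] the spectra of $B_0,\dots,B_m$, or the spectra of $L_0,\dots,L_{2m}$;
\item[(b)] the spectrum of $\Delta$ and the spectrum of one operator $B_N$ or $L_N$ with $N\geq N_0(n)$;
\item[(c)] the spectrum of one operator $L_{A,N}$ with $N\geq N_0(n)$ and $A=A(n,N)$.
\end{enumerate}
\end{thm}

\subsection{Proof}

Put $k=2m$, so that $k$ is even, $k\geq4$ and $k>n/2$. Let $P_N$, $d$ and $I_j$ be as in Technical Theorem \ref{tech:tensor}. In each case we show that the data bound $U_k$ and include the spectrum of an admissible operator. Technical Theorem \ref{tech:rescale}, with $p=k$, then gives precompactness. The last step deals with limits and diffeomorphism types.

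\subsubsection{Tensors of low rank}

The data in (a) are the spectra of $P_0,\dots,P_d$. By \eqref{eq:top} they determine $I_d$, and $U_k\leq I_d/c_0$. The operator $P_0=\Delta$ is admissible.

\subsubsection{Two spectra}

Lemma \ref{lem:int}(2) gives $|I_j|\leq CY_k$. Since $k$ is even, \eqref{eq:garding} gives $a_k(\Delta)+C'U_k\geq cY_k$. Hence there is a positive integer $Q$, depending only on $n$, such that
$$|I_j|\leq Q\left(a_k(\Delta)+QU_k\right)\qquad(0\leq j<d).$$
Let $s_N=\sum_{j<d}\binom Nj$. From \eqref{eq:poly} and \eqref{eq:top},
$$(-1)^dn^{-N}a_k(P_N)+Qs_N\,a_k(\Delta)\geq\left(c_0\binom Nd-Q^2s_N\right)U_k.$$
As polynomials in $N$, $\binom Nd$ has degree $d$ and $s_N$ has degree $d-1$. Choose $N_0(n)\geq2$ so that the coefficient of $U_k$ is at least $1$ for all $N\geq N_0(n)$, for both types of operator. Then, on every Riemannian $n$-manifold,
\begin{equation}\label{eq:key}
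\int_M|\Rm|^k\leq(-1)^dn^{-N}a_k(P_N)+Qs_N\,a_k(\Delta)\qquad(N\geq N_0(n)).
\end{equation}
So the data in (b) bound $U_k$, and they include the spectrum of $\Delta$.

\subsubsection{One spectrum}

Take $P_N=L_N$, so that $d=k$ is even, and define
$$A=A(n,N)=n^NQs_N.$$
Since $a_k(L_{A,N})=a_k(L_N)+A\,a_k(\Delta)$, inequality \eqref{eq:key} becomes
$$\int_M|\Rm|^k\leq n^{-N}a_k(L_{A,N}).$$
We must check that $L_{A,N}$ is admissible. If a loop has holonomy $h\in O(n)$, the trace of parallel transport on our bundle is $A+(\tr h)^N$. This is positive, because $A>n^N$.

For the second condition we apply (H2) with index $l$. Each component $\nabla_{i_1}\cdots\nabla_{i_{l-2}}\Rm$ is an algebraic curvature tensor. The trace of the terms displayed in (H2) is the sum, over these components, of a quadratic form $\mathcal Q_l$ on the finite dimensional space of algebraic curvature tensors. Here $V=0$ on $\R^A$ and $V=q_N$ on $TM^{\otimes N}$. With $n$, $N$ and $A$ fixed,
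$$\lim_{l\to\infty}l^{-2}\mathcal Q_l=\tr\,(S\,\mathrm{Id}-4V)^2=AS^2+\tr\,(S\,\mathrm{Id}-4q_N)^2.$$
This limit is nonnegative, and it vanishes only if $S=0$ and $q_N=0$. Since $N\geq2$, $\tr X_a=0$ and $\tr X_aX_b=-2\delta_{ab}$, formula \eqref{eq:q} gives
$$\tr\left(q_N\circ(X_a\otimes X_b\otimes\mathrm{Id}\otimes\dots\otimes\mathrm{Id})\right)=-8n^{N-2}\cR_{ab}.$$
So $q_N=0$ implies $\cR=0$, and the limit is positive definite. Therefore $\mathcal Q_l$ is positive definite for all $l\geq l_0(n,N)$.

The terms omitted in (H2) are combinations of complete contractions with at least three factors. By Lemma \ref{lem:int}(2), for each $l\geq l_0$ there are $c,C>0$, independent of the manifold, with
$$(-1)^la_l(L_{A,N})\geq cW_l-CU_l.$$
Thus $L_{A,N}$ is admissible.

\subsubsection{Limits and diffeomorphism types}

We have proved precompactness in all three cases. By the min-max principle, each eigenvalue of $B_N$, $L_N$ or $L_{A,N}$ depends continuously on the metric in the $C^\infty$ topology. A limit therefore has the prescribed spectra, and the set is compact. A sequence of pairwise nondiffeomorphic members would have no convergent subsequence, so there are only finitely many diffeomorphism types. \hfill$\Box$

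\medskip
\textbf{Remarks}
\begin{enumerate}
\item In part (b), the second spectrum enters only through the number $a_k(P_N)$. So the scalar spectrum and one further heat coefficient already give compactness.
\item The integers $N_0(n)$ and $A(n,N)$ can in principle be computed from the universal polynomials in (H1). We have not estimated them, and we do not claim that the ranks in part (a) are the smallest possible.
\end{enumerate}

\end{document}
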